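\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Disc}{\operatorname{Disc}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Integrability of word measures]{Integrability of word measures on semisimple groups, uniformly in the rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

Let $w$ be a non-trivial word of length $\ell$ in the free group on $r$ letters, and let $G$ be a compact connected semisimple Lie group. Substituting independent Haar-random elements of $G$ for the letters, one obtains a probability measure $\tau_{w,G}$ on $G$, the \emph{word measure}. By a theorem of Borel \cite{Bo} the word map $G^r\to G$ is dominant, so this measure has a density. The density is often unbounded, but it belongs to $L^{1+\epsilon}$ for some $\epsilon>0$. Glazer, Hendel and Sodin \cite{GHS} raised the question whether $\epsilon$ can be chosen to depend on $w$ alone.

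Several consequences of a positive answer have been established by other means. Larsen, Shalev and Tiep \cite{LST} proved that a product of $O(\ell^4)$ words in disjoint letters defines a flat morphism. Glazer and Hendel \cite{GH}, extending the work of Aizenbud and Avni \cite{AA} on commutators, proved that with $O(\ell^4)$ factors the fibers also have rational singularities near $(1,\dots,1)$. For $G=SU(n)$, Avni, Glazer and Larsen \cite{AGL} obtained small ball and Fourier estimates, and showed that a number of convolutions depending only on $w$ makes the density bounded.

In this paper we answer the question. We prove that the density is in $L^{1+\epsilon}$ for every $\epsilon<1/(42\ell^2)$, and that the same holds for all semisimple groups over all local fields of characteristic zero. Outside type $A$ one can take $\epsilon<1/(22\ell)$. For words not in the commutator subgroup one can take $\epsilon<1/(2\ell)$ in every type, whereas $\epsilon=1/(\ell-1)$ fails for $x^\ell$. It follows that a product of $42\ell^2+2$ words in disjoint letters is flat with rational singularities at \emph{every} point. It is the exponents that are uniform here. Our multiplicative constants depend on $G$, so we do not recover the estimates of \cite{AGL} whose constants are independent of $n$.

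The proof rests on the Peter-Weyl decomposition. The Jacobian of a word map has degree growing with the rank, so its degree alone says little about its singularities. We show that these are governed by the coordinates of a leading highest weight in the basis of fundamental weights, and that these coordinates are bounded in terms of $w$.

\textsc{Contents of the paper}. In \S\ref{sec:prelim} we fix notation and look at the power words. In \S\ref{sec:weights} we bound the log canonical threshold of a function on a semisimple group by its leading weights. The main estimate is stated in \S\ref{sec:jac} and proved there, except for a class of words in type $A$ whose leading terms cancel. These are treated in \S\ref{sec:typeA}. We collect the consequences in \S\ref{sec:conclusion}. Two auxiliary lemmas are proved in the Appendix, \S\ref{sec:appendix}.

\section{Words and thresholds}
\label{sec:prelim}

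\subsection{Notation and preliminaries}

Until \S\ref{sec:conclusion}, algebraic groups are complex.
\begin{itemize}
\item $G$ is a simply connected semisimple group of rank $n$, with maximal torus $T$, Weyl group $W$, simple roots $\alpha_k$ and fundamental weights $\omega_k$. We put $\rho=\sum\omega_k$. For simple $G$, the Coxeter number is $h_G$.
\item We write $\lambda\le\lambda'$ if $\lambda'-\lambda$ is a non-negative combination of simple roots. For dominant $\lambda$ we set
\[ \|\lambda\|=\max_k\la\lambda,\alpha_k^\vee\ra. \]
\item The involution $-w_0$ is denoted by $*$. A weight or cocharacter fixed by it is \emph{symmetric}. The involution is trivial except in types $A_n$ ($n\ge2$), $D_n$ ($n$ odd) and $E_6$.
\item $V_\lambda$ is the irreducible representation with highest weight vector $v_\lambda$, and $v_\lambda^*$ is the coefficient of $v_\lambda$ in a weight basis. Put $\Delta_\lambda(g)=\la v_\lambda^*,gv_\lambda\ra$. The character of $V_{\omega_k}$ is $\chi_k$.
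\item $z_k(s)$ is the image of $\left(\begin{smallmatrix}s&-1\\1&0\end{smallmatrix}\right)$ in the $SL_2$-subgroup attached to $\alpha_k$.
\end{itemize}

Conventions about words:
\begin{itemize}
\item A \emph{letter} is one of the $2r$ symbols $x_i^{\pm1}$. Until \S\ref{sec:conclusion}, $w=a_1\cdots a_\ell$ is cyclically reduced, $\ell\geq1$, and the indices are read modulo $\ell$.
\item $m_i$ is the number of occurrences of $x_i^{\pm1}$ in $w$, and $m=\max m_i\le\ell$.
\item $\#_w(z)$ is the number of positions at which a string $z$ occurs in the cyclic word $w$. We call $w$ \emph{balanced} if $\#_w(z)=\#_{w^{-1}}(z)$ for all strings of length $2$.
\end{itemize}
A balanced word lies in the commutator subgroup. The commutator itself is not balanced.

We will often use Borel's theorem \cite{Bo}: the word map $G^r\to G$ of a non-trivial word is dominant.

\subsection{Log canonical thresholds}

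For an ideal $\mathfrak a=(F_1,\dots,F_N)$ on a complex manifold, $\lct_x(\mathfrak a)$ is the supremum of the $c$ for which $(\max|F_j|)^{-2c}$ is integrable near $x$. We put $\lct(\mathfrak a)=\inf_x\lct_x(\mathfrak a)$. The following two properties are standard, see \cite{DK}.
\begin{itemize}
\item \emph{Restriction.} If $\pi$ is a holomorphic map of manifolds and $F\circ\pi\not\equiv0$, then $\lct_{\pi(y)}(F)\ge\lct_y(F\circ\pi)$. (For a general $\pi$, apply the case of a submanifold to the graph.)
\item \emph{Semicontinuity.} If $P_t$ is a holomorphic family of germs at $0$, then $\lct_0(P_t)\ge\lct_0(P_0)$ for small $t$.
\end{itemize}

Denote by $\Jac(w)$ the ideal on $G^r$ generated by the maximal minors of the differential of the word map. Word measures are in $L^{1+\epsilon}$ as soon as $\epsilon<\lct(\Jac(w))$, by a result of \cite{GHS} recalled as Lemma \ref{lem:push}. Thus our task is to bound this threshold from below.

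\subsection{The power words}
\label{sec:powers}

Let $w=x^m$ with $m\ge2$, and consider $SU(mq)$ with $q$ even. The class of matrices having each $m$th root of unity as an eigenvalue of multiplicity $q$ has codimension $mq^2-1$, and $w$ maps it to $1$. Hence the ball of radius $\delta$ around $1$ has word measure at least $c\,\delta^{mq^2-1}$. If the density is in $L^{1+\epsilon}$, H\"older's inequality gives
\[ \frac{\epsilon}{1+\epsilon}\le\frac{mq^2-1}{m^2q^2-1}<\frac1m, \]
so $\epsilon<1/(m-1)$. The same dimension count shows that $x_1^m\cdots x_t^m$ is not flat on $SL_{mq}$ for $t\le m$.

\section{Leading weights}
\label{sec:weights}

In this section $H$ is any simply connected semisimple group, and we use the notation above for it. Later $H$ will be $G^r$.

\subsection{Degrees}

A regular function on $H$ has a unique finite expansion
\[ F(x)=\sum_\lambda\tr_{V_\lambda}(A_\lambda x),\qquad A_\lambda\in\operatorname{End}V_\lambda. \]
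The $\lambda$ with $A_\lambda\neq0$ are the \emph{weights} of $F$, and they form the set $\supp F$. Each weight of a product is at most a sum of weights of the factors. The vector fields coming from the two-sided action of $H\times H$ do not enlarge the support.

For a dominant cocharacter $\xi$, put
\[ \deg_\xi F=\max\{\la\lambda,\xi\ra\mid\lambda\in\supp F\}, \]
and call the weights attaining the maximum \emph{$\xi$-leading}. This is the filtration underlying the horospherical contraction of \cite{Po}.

\begin{lemma}
\label{lem:deg}
The degree in $t$ of $F(g\xi(t)h)$ is at most $\deg_\xi F$, with equality for generic $g,h\in H$. In particular, $\deg_\xi$ is additive on products.
\end{lemma}
\emph{Proof}: Let $\Pi_\lambda$ be the projection of $V_\lambda$ onto the top eigenspace of $\xi$. The coefficient of $t^{\deg_\xi F}$ is $\sum\tr(\Pi_\lambda hA_\lambda g)$, summed over the leading weights, and no higher power occurs. By irreducibility $\Pi_\lambda hA_\lambda\ne0$ for generic $h$. Then the sum is a non-zero function of $g$. $\Box$

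\subsection{The threshold}

\begin{prop}
\label{prop:key}
Let $F\neq0$ be a regular function on $H$, and let $\xi$ be a symmetric dominant cocharacter. If $\|\lambda\|\le M$ for all $\xi$-leading weights $\lambda$ of $F$, then $\lct(F)\ge1/M$.
\end{prop}
\emph{Proof}: Replacing $\xi$ by $N\xi+2\rho^\vee$ with $N$ large only shrinks the set of leading weights, so we may assume that $\xi$ is strictly dominant.

Grade the functions on the maximal unipotent subgroup $U$ by the action $t\cdot u=\xi(t)u\xi(t)^{-1}$. Fix a reduced word $(i_1,\dots,i_L)$ for $w_0$, and put $\sigma=z_{i_1}(0)\cdots z_{i_L}(0)$. The matrix coefficient of $u$ on $V_\lambda$ from weight $\nu$ to weight $\nu'$ is homogeneous of degree $\la\nu'-\nu,\xi\ra$. Since $\xi$ is symmetric, this degree is at most $2\la\lambda,\xi\ra$. Equality holds only for the coefficient $\Delta_\lambda(u\sigma)$, from the lowest weight to the highest.

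Let $x\in H$. Choose generic $g,h\in H$, put $k=g^{-1}xh^{-1}$, and consider the polynomial
\[ P(u,u')=F(g\,u\,k\,u'h) \]
on $U\times U$. By restriction, $\lct_x(F)\ge\lct_{(1,1)}(P)$. The homogeneous part of $P$ of the highest possible degree $d=2\deg_\xi F$ is
\[ P_0=\sum_{\lambda\text{ leading}}\Delta_\lambda(\sigma^{-1}k)\,\la v_\lambda^*,\sigma^{-1}hA_\lambda gv_\lambda\ra\;\Delta_\lambda(u\sigma)\Delta_\lambda(u'\sigma). \]
For generic $g,h$, none of the constants in this sum vanishes. The polynomials $t^dP(t^{-1}\cdot u,t^{-1}\cdot u')$ form a holomorphic family with value $P_0$ at $t=0$. For $t\neq0$ they have the same threshold at $(1,1)$ as $P$. By semicontinuity it suffices to show that $\lct(P_0)\ge1/M$.

Use the coordinates on $U$ given by $u\sigma=z_{i_1}(s_1)\cdots z_{i_L}(s_L)$. The covector $v_\lambda^*\circ z_i(s)$ is a polynomial in $s$ of degree $\la\lambda,\alpha_i^\vee\ra$, whose top coefficient is again $v_\lambda^*$. Therefore, as in the work of Knutson \cite{Kn}, the lexicographically leading monomial of $\Delta_\lambda(u\sigma)$ is
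\[ \prod_j s_j^{\la\lambda,\alpha_{i_j}^\vee\ra}. \]
These monomials are different for different $\lambda$. So all exponents in the leading monomial of $P_0$ are at most $M$.

Let $c<1/M$. If $Q$ is a polynomial in one variable, of degree at most $M$ and with top coefficient $Q_1$, then factoring $Q$ and applying H\"older's inequality gives
\[ \int_{|s|\le R}|Q(s)|^{-2c}\le C(R,M,c)\,|Q_1|^{-2c}. \]
Applying this to the variables of $P_0$ one after the other, we find that $|P_0|^{-2c}$ is locally integrable. $\Box$

\section{The Jacobian}
\label{sec:jac}

From now on $H=G^r$, and a cocharacter of $G$ is regarded as a diagonal cocharacter of $H$. We put
\[ \mu=(m_1\rho,\dots,m_r\rho), \]
so that $\la\mu,\xi\ra=\ell\sum_k\la\omega_k,\xi\ra$.

\subsection{Turns}
\label{sec:turns}

Let $\xi$ be a symmetric dominant cocharacter of $G$. Choose $\sigma\in G$ with $\sigma\xi(t)^{-1}\sigma^{-1}=\xi(t)$. Under the substitution $x_i=g_i\xi(t)h_i$, each letter $a$ takes the form $L_a\xi(t)R_a$, where
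\[ L_{x_i}=g_i,\quad R_{x_i}=h_i,\qquad L_{x_i^{-1}}=h_i^{-1}\sigma^{-1},\quad R_{x_i^{-1}}=\sigma g_i^{-1}. \]
The $2r$ elements $R_a$ are independent variables, and $L_a=R_{a^{-1}}^{-1}\sigma^{\pm1}$. For a reduced string $aa'$ define the \emph{turn}
\[ S_{aa'}=R_aL_{a'}. \]
It involves the two distinct variables $R_a$ and $R_{a'^{-1}}$, so it takes all values in $G$. The value of $w$ is conjugate to $\prod_p\xi(t)S_{a_pa_{p+1}}$.

Let $G_\xi$ be the centralizer of $\xi$. A generic $S\in G$ lies in the big cell $U_\xi^-G_\xi U_\xi^+$, and we denote its middle factor by $[S]$. Since $\Pi_\lambda S\,\Pi_\lambda=[S]\Pi_\lambda$, we have
\begin{equation}
\label{eq:lead}
\chi_k(w)=t^{\ell\la\omega_k,\xi\ra}\bigl(\chi_k^\xi(\bar w)+O(t^{-1})\bigr),\qquad \bar w=\prod_p[S_{a_pa_{p+1}}]\in G_\xi.
\end{equation}
Here $\chi_k^\xi$ is the irreducible character of $G_\xi$ with highest weight $\omega_k$. These $n$ characters are algebraically independent, because their highest weights are linearly independent.

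\begin{lemma}
\label{lem:comp}
Let $f$ be a regular function on $G$ having a greatest weight $\lambda$, and suppose that $\lambda$ is symmetric. Then $f\circ w$ has greatest weight $(m_1\lambda,\dots,m_r\lambda)$.
\end{lemma}
\emph{Proof}: As a function of $x_i$, a matrix coefficient of $w$ on $V_\nu$ is a matrix coefficient of a tensor product of $m_i$ factors $V_\nu$ or $V_{\nu^*}$. Hence all weights of $f\circ w$ are at most the stated one. For strictly dominant $\xi$, the coefficient of $t^{\ell\la\lambda,\xi\ra}$ in $f(w)$ is
\[ \la v_\lambda^*,R_{a_\ell}A_\lambda L_{a_1}v_\lambda\ra\prod_{p<\ell}\Delta_\lambda(S_{a_pa_{p+1}}). \]
As $w$ is cyclically reduced, each factor is a non-zero function. So the stated weight occurs. $\Box$

\begin{lemma}
\label{lem:dom}
Let $\xi$ be strictly dominant. If $*$ is trivial or $w$ is not balanced, then $(g,h)\mapsto\bar w\in T$ is dominant.
\end{lemma}
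\emph{Proof}: Choose a string $aa'$ occurring in $w$, and put $N=\#_w(aa')$ and $N'=\#_w(a'^{-1}a^{-1})$. If $w$ is not balanced, choose it with $N\ne N'$. Vary $R_a$ so that $S_{aa'}=z_1(s_1)\cdots z_n(s_n)$, keeping the other $R$'s fixed and generic.

For $i\ne k$ the element $z_i(s)$ fixes $v_{\omega_k}$ and $v^*_{\omega_k}$, so $\Delta_{\omega_k}(S_{aa'})=s_k$. The opposite turn is $\sigma^{\pm1}S_{aa'}^{-1}\sigma^{\pm1}$, and on it $\Delta_{\omega_k}$ is a non-zero constant times $s_{k^*}$. Every other turn involves a third variable $R$, so all $\Delta_{\omega_k}$ are non-zero on it at $s=0$. Therefore
\[ \omega_k(\bar w)=s_k^{N}s_{k^*}^{N'}\cdot(\text{a unit at }s=0). \]
As $s\to0$, the matrix $(s_j\partial_j\log\omega_k(\bar w))$ tends to $N+N'*$, which is invertible. $\Box$

\subsection{An element of the Jacobian ideal}

For $Y_1,\dots,Y_n$ in the Lie algebra of $H\times H$, viewed as vector fields on $H$, put
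\[ J_w=\det\bigl(Y_j(\chi_k\circ w)\bigr)_{j,k=1}^n. \]
If $x_i$ occurs $m_i^+$ times and $x_i^{-1}$ occurs $m_i^-$ times, then the weights of $\chi_k\circ w$ are at most $(m_i^+\omega_k+m_i^-\omega_k^*)_i$. Hence all weights of $J_w$ are at most $\mu$.

\begin{lemma}
\label{lem:indep}
Let $f_1,\dots,f_n$ be a basis of the span of the $\chi_k\circ w$. Suppose that on some irreducible algebraic family of pairs $(g,h)$ we have
\[ f_k(g\xi(t)h)=t^{n_k}\bigl(c_k+O(t^{-1})\bigr), \]
where the $c_k$ are algebraically independent functions on the family. Then $\deg_\xi J_w\ge\sum n_k$ for a suitable choice of the $Y_j$.
\end{lemma}
\emph{Proof}: Take a smooth point of the family and $n$ tangent vectors on which $dc_1\wedge\dots\wedge dc_n$ is non-zero. Since $H\times H$ acts transitively on the pairs $(g,h)$, these vectors are induced by elements $Y_j$ of its Lie algebra. At this point $J_w(g\xi(t)h)$ has degree $\sum n_k$ in $t$. Now apply Lemma \ref{lem:deg}. $\Box$

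\smallskip
By \eqref{eq:lead} and Lemmas \ref{lem:dom} and \ref{lem:indep}, if $*$ is trivial or $w$ is not balanced, then $\mu$ is a weight of a suitable $J_w$. In particular, for the one-letter word $x$ we can fix a function $J_x$ on $G$ with greatest weight $\rho$. Define
\[ F_w=(J_x\circ w)\cdot J_w. \]
By Lemmas \ref{lem:deg} and \ref{lem:comp}, all weights of $F_w$ are at most $2\mu$, and
\begin{equation}
\label{eq:degF}
\deg_\xi F_w=\la\mu,\xi\ra+\deg_\xi J_w.
\end{equation}

\begin{lemma}
The function $F_w$ belongs to $\Jac(w)$.
\end{lemma}
\emph{Proof}: Trivialize the tangent bundle of $G$ by right translations, and let $\nabla\chi_k(g)\in\mathfrak g$ be the gradient with respect to the Killing form. Put $N=\dim G-n$. There is a constant $C\neq0$ such that, for all $X_i,Z_j\in\mathfrak g$,
\begin{multline*}
\det\bigl((1-\operatorname{Ad}g)X_1,\dots,(1-\operatorname{Ad}g)X_N,Z_1,\dots,Z_n\bigr)\\
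=C\det(X_1,\dots,X_N,\nabla\chi_1,\dots,\nabla\chi_n)\,\det\bigl(d\chi_k(Z_j)\bigr).
\end{multline*}
Indeed, by equivariance and density it is enough to check this for $g\in T$. There it says that $\prod_\alpha(1-\alpha(g))$, taken over all roots, is a constant times the square of the Jacobian of $(\chi_1,\dots,\chi_n)$ on $T$. This holds because that Jacobian is a constant times the Weyl denominator \cite{St}.

Now put $g=w(x)$ and $Z_j=dw(Y_j)$. The vector $(1-\operatorname{Ad}g)X$ is the image under $dw$ of the vector field of simultaneous conjugation by $X$. So the left side lies in $\Jac(w)$. Left and right derivatives of a class function agree, so for suitable $X_i$ the first determinant on the right is $J_x(g)$. The second one is $J_w$. $\Box$

\subsection{The main estimate}

\begin{thm}
\label{thm:main}
Let $G$ be simple. Then $\lct(\Jac(w))\ge1/M$, where one can take
\begin{enumerate}
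\item $M=2m$, if $*$ is trivial or $w$ is not balanced;
\item $M=22m$, in types $D_n$ ($n\geq5$ odd) and $E_6$;
\item $M=42m\ell$, in type $A$.
\end{enumerate}
\end{thm}

In each case we apply Proposition \ref{prop:key} to $F_w$. Part (3) is proved in the next section.

\smallskip
\emph{Proof of} (1): For a suitable $J_w$ and strictly dominant $\xi$, the only leading weight of $F_w$ is $2\mu$, and $\|2\mu\|=2m$. $\Box$

\smallskip
\emph{Proof of} (2): By Borel's theorem we can always choose $J_w\neq0$. Pairing with the highest coroot shows that a dominant weight $\lambda\le2m\rho$ satisfies $\|\lambda\|\le2m(h_G-1)$. Hence for every simple $G$
\begin{equation}
\label{eq:crude}
\lct(\Jac(w))\ge\frac1{2m(h_G-1)}.
\end{equation}
This settles $E_6$, where $h_G=12$.

Let $G=\mathrm{Spin}_{2n}$ with $n\ge5$ odd. Consider the commuting subgroups $G'=\mathrm{Spin}_{2n-6}$ and $G''=\mathrm{Spin}_6$. Let $\xi$ be a cocharacter of the maximal torus $T'$ of $G'$ whose standard coordinates are positive and strictly decreasing. It is dominant and symmetric for $G$, strictly dominant for $G'$, and $G_\xi=T'G''$.

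The involution $*$ of $G'$ is trivial, so we can take $\sigma\in G'$. Let $h_i\in G'$ and $g_i\in G'G''$. Then $\bar w$ is the product of the corresponding element of $T'$ for the group $G'$ and a conjugate of a value of $w$ in $G''$. By Lemma \ref{lem:dom} and Borel's theorem, the functions $\chi_k^\xi(\bar w)$ are algebraically independent. By Lemma \ref{lem:indep} and \eqref{eq:degF}, $\deg_\xi F_w=\la2\mu,\xi\ra$ for a suitable $J_w$.

Each component of a leading weight therefore has the form
\[ 2m_i\rho-\gamma_{n-2}\alpha_{n-2}-\gamma_{n-1}\alpha_{n-1}-\gamma_n\alpha_n,\qquad\gamma_k\ge0. \]
Its restriction to $G''$ is dominant. Since $h_{G''}=4$, its last three coordinates are at most $6m$. Since $\alpha_{n-2}$ has coefficient $4$ in the sum of the positive roots of $G''$, we have $\gamma_{n-2}\le4m$. So the remaining coordinates are at most $6m$ as well. $\Box$

\section{Balanced words}
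\label{sec:typeA}

In this section $G=SL_d$ and $w$ is balanced. The functions $\chi_k(w)$ and $\chi_{d-k}(w)=\chi_k(w^{-1})$ may now have the same leading term, and we need the first term in which they differ.

A non-trivial element of a free group is not conjugate to its inverse. So there is a smallest length $K+2$ of a string on which
\[ \nu=\#_w-\#_{w^{-1}} \]
does not vanish, and $1\le K\le\ell-2$. Since $w$ lies in the commutator subgroup, its value is unchanged when the $x_i$ are rescaled. We may therefore take the $g_i$ in $GL_d$.

\subsection{The first difference}

Put $y=1/t$, fix $k$, and write matrices in blocks of sizes $k$ and $d-k$. Suppose that each letter has the form $L_a\Xi_aR_a$, with $L_a,R_a$ constant and $\Xi_a=\diag(\Xi_a^+,\Xi_a^-)$. Assume that
\[ \Xi_a^-Z(\Xi_a^+)^{-1}=y\,\Theta_a(Z)+O(y^2) \]
for constant linear maps $\Theta_a$ on the $(d-k)\times k$ matrices. Write the turns as
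\[ S_{aa'}=\begin{pmatrix}P&Q\\Q'&P'\end{pmatrix},\qquad P''=P'-Q'P^{-1}Q, \]
assuming that all the blocks $P$ are invertible.

\begin{lemma}
\label{lem:diff}
We have $\chi_k(w)/\chi_k(w^{-1})=1+y^KD+O(y^{K+1})$, where
\begin{equation}
\label{eq:D}
D=\sum\nu(aza')\,\tr\Bigl[(P^{-1}Q)_{az_1}\cdot\Psi_{z_1z_2}\circ\cdots\circ\Psi_{z_{K-1}z_K}\circ\Theta_{z_K}\bigl((Q'P^{-1})_{z_Ka'}\bigr)\Bigr].
\end{equation}
The sum is over the reduced strings $aza'$ with $z=z_1\cdots z_K$, and $\Psi_{aa'}(Z)=\Theta_a(P''_{aa'}ZP_{aa'}^{-1})$.
\end{lemma}
\emph{Proof}: The matrix $\Xi_aS_{aa'}$ sends the graph of $Z$ to the graph of
\[ \Phi_{aa'}(Z)=\Xi_a^-(Q'+P'Z)(P+QZ)^{-1}(\Xi_a^+)^{-1}. \]
This map preserves the matrices with entries in $y\C[[y]]$, and on them
\begin{equation}
\label{eq:contr}
\Phi_{aa'}(Z)-\Phi_{aa'}(Z')=y\,\Psi_{aa'}(Z-Z')+O\bigl(y^2(Z-Z')\bigr).
\end{equation}
Hence there is a unique periodic sequence of such matrices with $Z_p=\Phi_{a_pa_{p+1}}(Z_{p+1})$.

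The graph of $Z_1$ is invariant under $\prod_p\Xi_{a_p}S_{a_pa_{p+1}}$. The ratios of the eigenvalues on the quotient to those on the graph are the eigenvalues of the derivative of the composite of the $\ell$ maps $\Phi$. They are therefore $O(y^\ell)$. Consequently, up to a factor $1+O(y^\ell)$, $\chi_k(w)$ equals the determinant on the graph, which is
\[ \prod_p\det(\Xi^+_{a_p}P_{a_pa_{p+1}})\cdot\exp\sum_p\tr\log\bigl(1+(P^{-1}Q)_{a_pa_{p+1}}Z_{p+1}\bigr). \]
The first product is the same for $w$ and $w^{-1}$, as $w$ is balanced.

Compare the $p$th term of the sum with the one obtained by starting the recursion from $Z_{p+K}=0$. The latter depends only on the $K+1$ letters $a_p,\dots,a_{p+K}$, so its sum over $p$ is the same for $w$ and $w^{-1}$. The true value is $Z_{p+K}=y\,\Theta(Q'P^{-1})+O(y^2)$. By \eqref{eq:contr}, the two terms differ, modulo $y^{K+1}$, by $y^K$ times the trace in \eqref{eq:D} for the string $a_p\cdots a_{p+K+1}$. Summing over $p$ and using $K+1\le\ell$ gives the formula. $\Box$

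\subsection{A family with independent leading terms}

Choose a prime $b$ with $2\ell<b<4\ell$. If $d<5b$, then \eqref{eq:crude} already gives part (3) of Theorem \ref{thm:main}. So we write
\[ d=2qb+d',\qquad q\ge2\text{ even},\quad b\le d'<5b. \]
For $1\le j\le q$ let
\[ \xi_j(t)=\diag(tI_{jb},\,I_{d-2jb},\,t^{-1}I_{jb}), \]
and put $\xi=\xi_1+\dots+\xi_q$. The eigenspaces of $\xi$ form $2q+1$ consecutive blocks. The middle one has size $d'$, and the others have size $b$.

\begin{prop}
\label{prop:A}
For every choice of $J_w$ we have $\deg_{\xi_j}J_w\le\la\mu,\xi_j\ra-K$. For a suitable choice, $\deg_\xi J_w\ge\la\mu,\xi\ra-qK$.
\end{prop}
\emph{Proof}: Define $f_k=\chi_k\circ w$, except that for $1\le j\le q$
\[ f_{d-jb}=\chi_{jb}(w)-\chi_{jb}(w^{-1}). \]
Then $J_w=\pm\det(Y_if_k)$. Lemma \ref{lem:diff}, applied with $\Xi_a=\xi_j(t)$ and generic $g,h$, gives $\deg_{\xi_j}f_{d-jb}\le\ell\la\omega_{d-jb},\xi_j\ra-K$. This proves the first statement. For the second we construct a family to which Lemma \ref{lem:indep} applies.

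\smallskip
\emph{The family.} Write $\C^d=(\operatorname{Sym}^{2q}\C^2)^{\oplus b}\oplus\C^{d'-b}$, so that the $j$th block is spanned by the $j$th weight vectors of the $b$ summands, with $\C^{d'-b}$ added to the middle block. The group $(SL_2)^b$ acts, trivially on the last summand. Let $\sigma$ be the Weyl element in every factor. It reverses the blocks up to scalars, and it is the identity on the middle block because $q$ is even.

Take $x_i=g_il_i\xi(t)h_i$ with $g_i,h_i\in(SL_2)^b$ and $l_i$ block diagonal. Each letter is then $L_a\,l_a\xi(t)\,R_a$, where $L_a,R_a$ are formed from $g_i,h_i$ as in \S\ref{sec:turns}, and $l_{x_i}=l_i$, $l_{x_i^{-1}}=\sigma l_i^{-1}\sigma^{-1}$. The first $q$ blocks $A_a^1,\dots,A_a^q\in GL_b$ of the $l_a$ are independent variables for all $2r$ letters. The middle blocks are $B_i^{\pm1}$ with $B_i\in GL_{d'}$.

A turn is a $b$-tuple of $2\times2$ matrices $S$. We record their quantities
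\[ \pi=S_{11},\qquad\kappa^+=S_{12}/S_{11},\qquad\kappa^-=S_{21}/S_{11} \]
as diagonal $b\times b$ matrices. In the Gauss decomposition of the turn on $\C^d$, the diagonal factor is $\pi^{2q+2-2j}$ on block $j\leq q$ and the identity on the middle block. The blocks $(j,j+1)$ and $(j+1,j)$ of the two unipotent factors are non-zero constant multiples of $\kappa^+$ and $\kappa^-$, padded by zeros when $j=q$.

We fix generic $g_i,h_i$ and let the $A$'s and $B$'s vary.

\smallskip
\emph{The spectra of the blocks.} For $j\le q$ let
\[ u_j=\prod_pA^j_{a_p}\pi_{a_pa_{p+1}}^{2q+2-2j}, \]
and let $v_j$ be the same product for $w^{-1}$. We have $\det u_j=\det v_j$. Write $e_s$ for the trace on the $s$th exterior power. By \eqref{eq:lead}, the leading coefficient of $\chi_{(j-1)b+s}(w)$ is
\[ \det u_1\cdots\det u_{j-1}\cdot e_s(u_j)\qquad(1\le s\le b). \]
The same holds for $w^{-1}$ with $v_j$ in place of $u_j$. For $j=q+1$ it holds with $w(B)$ in place of $u_j$ and $1\le s<d'$.

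So the leading coefficients of the $d-1-q$ unmodified $f_k$ generate the same field as the $d-1-q$ functions
\begin{equation}
\label{eq:spec}
e_s(u_j)\ \ (1\le s\le b),\qquad e_s(v_j)\ \ (1\le s<b),\qquad e_s(w(B))\ \ (1\le s<d').
\end{equation}
When the $b$ components of each $g_i$ and $h_i$ coincide, the $\pi$'s are scalars. In that case the functions \eqref{eq:spec} are algebraically independent, by Lemma \ref{lem:two} of the Appendix and Borel's theorem. This is the non-vanishing of a Jacobian, so it also holds for generic $g_i,h_i$.

\smallskip
\emph{The differences.} Apply Lemma \ref{lem:diff} with $k=jb$ and $\Xi_a=l_a\xi(t)$, and call the resulting coefficient $D_j$. Then $f_{d-jb}$ has degree at most $\ell\la\omega_{d-jb},\xi\ra-K$ in $t$. Its coefficient in that degree is $D_j\det u_1\cdots\det u_j$.

The map $\Theta_a$ keeps only the block $(j+1,j)$ of $Z$. It multiplies this block on the left by block $j+1$ of $l_a$, and on the right by $(A_a^j)^{-1}$. Thus, up to a non-zero constant, \eqref{eq:D} reads
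\[ D_j=\sum\nu(aza')\,\tr\bigl(\kappa^+_{az_1}\,z^{(j+1)}\,\kappa^-_{z_Ka'}\,(z^{(j)})^{-1}\bigr). \]
Here $z^{(j)}=A^j_{z_1}\pi_{z_1z_2}^{2q+2-2j}A^j_{z_2}\cdots A^j_{z_K}$ for $j\le q$, and $z^{(q+1)}$ is the upper left $b\times b$ corner of $z(B)$.

Conjugate all of $A^1,\dots,A^j$ by one diagonal matrix $\diag(\tau_1,\dots,\tau_b)$. This matrix commutes with the $\pi$'s and $\kappa$'s. So the functions \eqref{eq:spec} do not change, and neither do the $D_{j'}$ with $j'\ne j$. We claim that $D_j$ does change. The coefficient of $\tau_2/\tau_1$ in it is
\begin{equation}
\label{eq:coef}
\sum_z\Bigl(\sum_{a,a'}\nu(aza')(\kappa^+_{az_1})_{11}(\kappa^-_{z_Ka'})_{22}\Bigr)\,(z^{(j+1)})_{12}\,\bigl((z^{(j)})^{-1}\bigr)_{21}.
\end{equation}

The last factors are linearly independent polynomials in the entries of the $(A_a^j)^{-1}$. Indeed, the monomial of the index path $2,3,\dots,K+1,1$ determines $z$. The factor $(z^{(j+1)})_{12}$ is a non-zero function of other variables. For $j=q$ this follows from Borel's theorem, since $z$ is a non-empty reduced word.

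It remains to see that the inner sum is non-zero for some $z$. Choose $z$ such that $\nu(aza')\ne0$ for some $a,a'$. The functions $(\kappa^+_{az_1})_{11}$, $a\neq z_1^{-1}$, are linearly independent: once $L_{z_1}$ is fixed, each is a non-constant function of its own variable $R_a$. The same is true of the $(\kappa^-_{z_Ka'})_{22}$. The two families depend on different factors of $(SL_2)^b$, so their products are linearly independent. Hence the inner sum is non-zero for generic $g_i,h_i$, and \eqref{eq:coef} does not vanish.

We have found, for each $j$, a direction which changes $D_j$ and fixes both \eqref{eq:spec} and the other $D_{j'}$. So all $d-1$ leading coefficients are algebraically independent, and Lemma \ref{lem:indep} gives the second statement. $\Box$

\subsection{The leading weights}

\emph{Proof of part} (3) \emph{of Theorem \ref{thm:main}}: By part (1) we may assume that $w$ is balanced. Choose $J_w$ as in Proposition \ref{prop:A}, and let $\lambda$ be a $\xi$-leading weight of $F_w$. By \eqref{eq:degF},
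\[ \la2\mu-\lambda,\xi_j\ra\ge K\quad\text{for all }j,\qquad\sum_j\la2\mu-\lambda,\xi_j\ra\le qK. \]
So each of these numbers equals $K$.

Write a component of $\lambda$ as $2m_i\rho-\sum\gamma_k\alpha_k$, with $\gamma_k\ge0$, and put $\gamma_0=\gamma_d=0$. We have just shown that $\gamma_k\le K$ whenever $k$ is the boundary of a block. Let $s_k=\gamma_{k+1}-\gamma_k$. The $k$th coordinate of our component is $2m_i+s_k-s_{k-1}$. It is non-negative, so $s_k\ge s_{k-1}-2m$.

Let $k+N$ be the first block boundary after $k$, so that $1\le N<5b$. Then
\[ K\ge\gamma_{k+N}-\gamma_k\ge N\bigl(s_k-m(N-1)\bigr), \]
whence $s_k\le K+5mb$. In the same way, the last boundary before $k$ gives $-s_{k-1}\le K+5mb$. Therefore
\[ \|\lambda\|\le2m+2K+10mb\le42m\ell, \]
and Proposition \ref{prop:key} completes the proof. $\Box$

\section{Conclusion}
\label{sec:conclusion}

We now let $G$ be any connected semisimple group over a field of characteristic zero, and $w$ any non-trivial word of length $\ell$. Let $M=M(w,G)$ be the largest of the constants which Theorem \ref{thm:main} assigns to the cyclic reduction of $w$ and the absolutely simple factors of $G$. In every case $M\le42\ell^2$.

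\begin{thm}
\label{thm:final}
\begin{enumerate}
\item Let $G$ be defined over a local field $k$ of characteristic zero. The image under $w$ of the Haar measure restricted to a compact subset of $G(k)^r$ has a density in $L^{1+\epsilon}$ for all $\epsilon<1/M$. In particular, this holds for $\tau_{w,G}$ on every compact connected semisimple Lie group.
\item Every non-empty fiber of $w\colon G^r\to G$ has log canonical threshold, and hence codimension, at least $\dim G/(M+1)$.
\item Let $w_1,\dots,w_t$ be non-trivial words in disjoint sets of letters, with $t\ge\max_i M(w_i,G)+2$. Then the word map of $w_1\cdots w_t$ is flat, and its fibers are reduced and have rational singularities.
\item Let $G$ be a compact connected simple Lie group, and let $0<s<1/m$. Then
\[ \Bigl|\int\chi\,d\tau_{w,G}\Bigr|\le C(w,G,s)\,\chi(1)^{1-s} \]
for all irreducible characters $\chi$. The measure $\tau_{w,G}^{*t}$ has a continuous density for $t>(2+2/h_G)m$.
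\end{enumerate}
\end{thm}
\emph{Proof}: (1). The image of $dw$ contains the vector fields tangent to conjugation, so conjugating $w$ does not change $\Jac(w)$. The threshold of this ideal is unchanged by field extensions and isogenies. For a product of groups it is the minimum of the thresholds for the factors. Thus it is at least $1/M$, and Lemma \ref{lem:push} applies.

(2). We may work over $\C$. The function $|g-g_0|^{-2c}$ on $G$ is locally integrable for $c<\dim G$. By (1) and H\"older's inequality, $|w(x)-g_0|^{-2c}$ is locally integrable whenever $c(1+1/\epsilon)<\dim G$ for some $\epsilon<1/M$.

(3). We may assume that $G$ is defined over $\Q$. By \cite[Theorem 3.4]{AA}, a morphism of smooth varieties has the stated properties if, over every $p$-adic field, it sends each locally constant compactly supported measure to a measure with continuous density. In our case it is enough to consider product measures. By (1), the image of such a measure is a convolution of $t$ compactly supported functions in $L^{t/(t-1)}$. This is continuous by Young's inequality.

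(4). We may assume that $G$ is simply connected and $w$ is cyclically reduced. The class function $\Disc$, equal to $\prod_\alpha(1-\alpha)$ on $T$, has greatest weight $2\rho$. By Lemma \ref{lem:comp} and Proposition \ref{prop:key}, $\lct(\Disc\circ w)\ge1/(2m)$ for \emph{every} $w$. So $|\Disc|^{-s/2}$ is $\tau_{w,G}$-integrable (cf.\ the proof of Lemma \ref{lem:push}).

Weyl's character formula gives $|\chi|\le|W|\,|\Disc|^{-1/2}$. Together with $|\chi|\le\chi(1)$, this yields
\[ |\chi|\le|W|^s\,\chi(1)^{1-s}\,|\Disc|^{-s/2}, \]
which proves the estimate. The Fourier series of $\tau_{w,G}^{*t}$ is then dominated by a constant times $\sum\chi(1)^{2-ts}$. This sum converges for $ts-2>2/h_G$ by \cite{LL}. $\Box$

\smallskip
By \S\ref{sec:powers}, the value $M=2m$ cannot be replaced by anything smaller than $m-1$. The only case in which we have not reached the right order of magnitude is that of balanced words in type $A$, where the factor $\ell$ comes from the size of the blocks. Part (4), which has no such loss, suggests the following.

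\begin{conj}
There is an absolute constant $c>0$ such that $\lct(\Jac(w))\ge c/m$ for all non-trivial words and all semisimple groups.
\end{conj}

\section{Appendix}
\label{sec:appendix}

\subsection{The spectra of two positive words}

\begin{lemma}
\label{lem:two}
Let $u,v$ be strings of length $\ell$ in a finite alphabet which are not rotations of each other, and let $b>2\ell$ be a prime. Substitute independent matrices $A_a\in GL_b$ for the symbols. Then the functions $e_s(u(A))$, $1\le s\le b$, and $e_s(v(A))$, $1\le s<b$, are algebraically independent.
\end{lemma}
\emph{Proof}: By Newton's identities we may consider $\tr u(A)^s$ and $\tr v(A)^s$ instead. Under the variation $A_a\mapsto(1+X)A_a$ of all the matrices, the differential of $\tr u(A)^s$ is $s\tr(X\Gamma_s(u))$, where
\[ \Gamma_s(u)=\sum_pu_p(A)^s \]
and $u_p$ runs over the $\ell$ rotations of $u$. It is enough to find a point at which these $2b-1$ matrices $\Gamma$ are linearly independent.

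Index rows and columns by $\Z/b$, and let $\zeta=e^{2\pi i/b}$. Let the only non-zero entries of $A_a$ be $(A_a)_{k,k+1}=\exp(c_a\zeta^k)$. For a string $z=z_0\cdots z_{\ell-1}$, the matrix $z(A)^s$ is supported on the positions $(k,k+s\ell)$, where its entries are
\[ \exp\Bigl(\zeta^k\theta_z\frac{\zeta^{s\ell}-1}{\zeta^\ell-1}\Bigr),\qquad\theta_z=\sum_jc_{z_j}\zeta^j. \]
For $s=1,\dots,b$ these supports are disjoint, and $\Gamma_b(u)=\ell I$. So we only need $\Gamma_s(u)$ and $\Gamma_s(v)$ to be independent for each $s<b$.

The numbers $1,\zeta,\dots,\zeta^{\ell-1}$ are independent over $\Q$. Hence for generic $c$, different strings have different $\theta_z$. Replace $c$ by $\delta c$ with $\delta$ small. For $0\le j<b$, the $j$th Fourier coefficient of the vector $(\exp(\delta\theta\zeta^k))_k$ is $(\delta\theta)^j/j!+O(\delta^{j+b})$. By Vandermonde's determinant, the vectors attached to at most $b$ distinct values of $\theta$ are linearly independent for small $\delta\neq0$.

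Thus the matrices $z(A)^s$ are linearly independent as $z$ runs over the at most $2\ell$ distinct rotations of $u$ and $v$. The matrices $\Gamma_s(u)$ and $\Gamma_s(v)$ are non-zero combinations of disjoint sets of them. $\Box$

\subsection{From thresholds to densities}

The following statement is due to Glazer, Hendel and Sodin \cite{GHS}. We include the short argument.

\begin{lemma}
\label{lem:push}
Let $\phi\colon X\to Y$ be a dominant morphism of smooth irreducible varieties over a local field $k$ of characteristic zero. Let $\epsilon>0$ be smaller than the log canonical threshold of its Jacobian ideal. Then $\phi$ sends every compactly supported measure with bounded density on $X(k)$ to a measure with density in $L^{1+\epsilon}$.
\end{lemma}
\emph{Proof}: We work in \'etale coordinates, with the absolute value given by the modulus of $k$. The maximal minors $j_I$ of $d\phi$ are the Jacobians of the maps $\phi_I=(\phi,x_I)$, where $x_I$ is a set of $\dim X-\dim Y$ coordinates. On a log resolution defined over $k$, the pull-back of $(\max_I|j_I|)^{-\epsilon}dx$ is locally comparable to a monomial density with all exponents greater than $-1$. So $(\max_I|j_I|)^{-\epsilon}$ is locally integrable on $X(k)$.

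Divide the support of the measure into pieces $C_I$ on which $|j_I|$ is the largest minor. The number of points with $j_I\ne0$ in a fiber of $\phi_I$ is bounded. Hence, by the change of variables formula, the density $f_I$ of the image of $C_I$ under $\phi_I$ satisfies
\[ \int f_I^{1+\epsilon}\le C\int_{C_I}|j_I|^{-\epsilon}<\infty. \]
Since $f_I$ has compact support, it stays in $L^{1+\epsilon}$ when the variables $x_I$ are integrated out. $\Box$

\end{document}
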